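\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cU}{{\cal U}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\ev}{{\bar 0}}
\newcommand{\od}{{\bar 1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\prf}{\noindent{\bf Proof: }}
\newcommand{\eop}{\hfill\rule{5pt}{5pt}\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\begin{center}
{\Large\bf Classification of the quantum deformations\\[3mm]
of the simple Lie superalgebras}
\end{center}
\begin{center}
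Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify, up to twist, the formal quantum deformations of all
finite-dimensional simple complex Lie superalgebras. Besides the triangular,
quasitriangular and periplectic types, there are exactly three sporadic
families. The Cartan type superalgebras $W(3)$ and $W(4)$ have one-parameter
deformations, with classical doubles $sl(4|3)$ and $osp(8|8)$, and the
periplectic deformation of $spe(4)$ acquires a second parameter. These families
have no universal $R$-matrix. For $psq(n)$, $W(n)$ with $n\ge5$, $S(n)$,
$\widetilde S(n)$ and $H(2k+1)$, every deformation is triangular. An explicit
$49\times49$ solution of the Yang--Baxter equation is attached to $W(3)$.
\end{abstract}

\def\abstractname{R\'esum\'e}
\begin{abstract}
Les d\'eformations quantiques formelles de toutes les superalg\`ebres de Lie
simples complexes de dimension finie sont class\'ees \`a twist pr\`es. Outre les
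types triangulaire, quasitriangulaire et p\'eriplectique, il existe exactement
trois familles sporadiques, associ\'ees \`a $W(3)$, $W(4)$ et $spe(4)$. Une
matrice $R$ explicite est construite pour $W(3)$.
\end{abstract}

\section{Introduction}

A simple complex Lie algebra has essentially one quantum deformation: up to a
twist and a change of parameter, it is the Drinfeld--Jimbo one \cite{Dr1,Dr2}.
The proof rests on the Whitehead lemmas and on the Killing form. For
superalgebras the Whitehead lemmas fail, and many simple superalgebras have no
even invariant form at all.

For $gl(1|1)$, Frappat, Hussin and Rideau \cite{FHR} applied the $R$-matrix
method \cite{FRT} to the list of $4\times4$ solutions of the Yang--Baxter
equation \cite{Hie} and obtained three families. No such list is available in
general, and the known deformations of larger superalgebras come from separate
constructions. The Drinfeld--Jimbo construction extends to superalgebras with a
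symmetrizable Cartan matrix \cite{KT,Ya,Ge}, whose classical $r$-matrices are
studied in \cite{LSe,Ka}. Olshanski \cite{Ol} quantized the non-simple
superalgebra $q(n)$ by observing that it is Lagrangian in $gl(n|n)$. Leites and
Shapovalov \cite{LS} gave further examples of this kind. Among them are the
periplectic superalgebra, quantized explicitly in \cite{AGG}, and the central
extension of $spe(4)$ inside the Poisson superalgebra $po(0|6)$.

Here we determine the complete list for every simple superalgebra. It contains
two quantum superalgebras of Cartan type, attached to $W(3)$ and $W(4)$, which
appear to be new. It also shows that the two known structures on $spe(4)$ are
the axes of a two-parameter family. The method is to classify classical doubles
instead of computing cohomology. For Lie algebras this idea was used by Stolin
\cite{St} and by Montaner, Stolin and Zelmanov \cite{MSZ}.

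\medskip

Let us fix the definitions. Lie superalgebras are finite-dimensional and
complex unless stated otherwise. Subspaces are graded, and maps, forms and
tensors are even. A superalgebra is {\em metric} if it has a nondegenerate
supersymmetric invariant form. A subspace is {\em Lagrangian} if it equals its
orthogonal.

A {\em cobracket} on $\g$ is a Lie superbialgebra structure
$\delta:\g\to\Lambda^2\g$. Its {\em double} $\fd=\g\oplus\g^*$ is metric, and
$\g$, $\g^*$ are Lagrangian subalgebras. Conversely, two complementary
Lagrangian subalgebras $\g$, $\fl$ of a metric superalgebra (a Manin triple)
define a cobracket on $\g$. Rescaling the form rescales the cobracket.

For $r\in\g\otimes\g$, set $\partial r(x)=[x\otimes1+1\otimes x,r]$. A cobracket
is {\em coboundary} if it equals $\partial r$ with $r\in\Lambda^2\g$. This
happens exactly when $\g$ has a $\g$-stable Lagrangian complement in $\fd$. It
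is {\em quasitriangular} if it equals $\partial r$ with $r\in\g\otimes\g$ and
\begin{equation}
[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0\,, \label{cybe}
\end{equation}
and {\em triangular} if moreover $r\in\Lambda^2\g$.

Two cobrackets $\delta,\delta'$ are {\em twists} of each other if there is an
isometric isomorphism of their doubles which is the identity on $\g$.
Equivalently $\delta'=\delta+\partial f$, where $f\in\Lambda^2\g$ solves
Drinfeld's twist equation \cite{Dr2}. We only need to know that this equation
is homogeneous of degree two in the pair $(\delta,f)$. The twists of $0$ are the
triangular cobrackets.

A {\em quantum deformation} of $\g$ is a topologically free Hopf superalgebra
$\cU$ over $\CC[[h]]$ with $\cU/h\cU=U(\g)$. Twisting conjugates the coproduct
by an element congruent to $1\otimes1$ modulo $h$. We use three known facts.
They are identities between universal formulae, so they hold for superspaces
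(see \cite{Ge}).
\begin{itemize}
\item[(Q1)] Every quantum deformation is the Etingof--Kazhdan quantization
$Q(\tg,\delta)$ of a Lie superbialgebra, free over $\CC[[h]]$, with
$\tg/h\tg=\g$ and $\delta\equiv0$ modulo $h$. Every such pair can be quantized,
and $\Delta-\Delta^{op}=\delta$ on $\tg$ to first order in $\delta$
\cite{EK,EE}.
\item[(Q2)] If $f\equiv0$ modulo $h$ solves the twist equation, then
$Q(\tg,\delta+\partial f)$ is a twist of $Q(\tg,\delta)$ \cite{EH}.
\item[(Q3)] If $r\equiv0$ modulo $h$ solves (\ref{cybe}) and $t=r+r_{21}$ is
invariant, then $Q(\tg,\partial r)$ is a twist of Drinfeld's quasitriangular
quasi-Hopf superalgebra $A(\tg,t)$ \cite{EK,Ge}. The latter is $U(\tg)$ with its
usual coproduct, the associator $\Phi(t_{12},t_{23})$ and $R=e^{t/2}$.
\end{itemize}

\section{Deformations of a simple superalgebra}

By Kac's theorem \cite{Kac}, a simple Lie superalgebra belongs to one of the
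following classes:
\begin{itemize}
\item basic: a simple Lie algebra, $sl(m|n)$ with $m\ne n$, $psl(n|n)$,
$osp(m|2p)$, $D(2,1;\alpha)$, $G(3)$ or $F(4)$;
\item strange: $spe(n)=P(n-1)$ or $psq(n)=Q(n-1)$, with $n\ge3$;
\item Cartan type: $W(n)$ with $n\ge3$, $S(n)$ with $n\ge4$, $\widetilde S(n)$
with $n\ge4$ even, or $H(n)$ with $n\ge5$.
\end{itemize}
The metric ones are the basic superalgebras and $H(2k)$. Their invariant form is
unique up to a scalar. The others have no nonzero even invariant bilinear form.

The superdimension $\dim\g_\ev-\dim\g_\od$ of $H(2k)$ is $-2$. The standard
dimension formulae show that the simple superalgebras of superdimension $0$ are
\begin{equation}
\begin{array}{c|cccccc}
\g & sl(p+1|p) & osp(2p|2p) & osp(2p+1|2p) & psq(n) & W(n) & H(2k+1)\\ \hline
\dim\g_\ev & 2p(p+1) & 4p^2 & 2p(2p+1) & n^2-1 & n2^{n-1} & 4^k-1
\end{array} \label{sd0}
\end{equation}
and those of superdimension $-1$ are
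\begin{equation}
\begin{array}{c|cc}
\g & spe(n) & S(m),\ m\ge5 \mbox{ odd}\\ \hline
\dim\g_\ev & n^2-1 & (m-1)2^{m-1}
\end{array} \label{sd1}
\end{equation}

We also recall the description of the Lagrangian subalgebras of a reductive Lie
algebra.

\setcounter{thm}{-1}
\begin{thm}\label{thmdel} {\rm\cite[Th\'eor\`eme 1]{De}}
Let $\mathfrak i$ be a Lagrangian subalgebra of a metric reductive Lie algebra.
There is a parabolic subalgebra $\fp=(\fm'\oplus\fm''\oplus\fz)\ltimes\fn$, with
nilradical $\fn$, semisimple ideals $\fm',\fm''$ and centre $\fz$ of the Levi
factor, such that $\mathfrak i=\fm\oplus\fz'\oplus\fn$. Here $\fm$ is the graph
of an isomorphism $\fm'\to\fm''$ and $\fz'$ is Lagrangian in $\fz$.
\end{thm}

Our main results are the following two theorems. The cobrackets $\delta_0$ and
$\delta_1$ which appear in them are constructed in Sections \ref{secP} and
\ref{secW}.

\begin{thm}\label{thmcl}
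Let $\delta$ be a cobracket on a simple Lie superalgebra $\g$, with double
$\fd$. Exactly one of the following holds.
\begin{itemize}
\item[$i)$] $\fd=\g\ltimes\g^*$ and $\delta$ is triangular.
\item[$ii)$] $\fd=\g\oplus\g$, the superalgebra $\g$ is metric and $\delta$ is
quasitriangular.
\item[$iii)$] $\fd$ is simple and $\delta$ is a twist of one of the following
cobrackets, where $a,b\in\CC^*$:
\[
\begin{array}{l|l|l|c}
\g & \mbox{cobracket} & \fd & \mbox{coboundary}\\ \hline
spe(n),\ n\ge3 & a\delta_0 & psl(n|n) & \mbox{yes}\\
spe(4) & a\delta_0+b\delta_1 & psl(4|4) & \mbox{no}\\
spe(4) & b\delta_1 & H(6) & \mbox{no}\\
W(3) & a\delta_0 & sl(4|3) & \mbox{no}\\
W(4) & a\delta_0 & osp(8|8) & \mbox{no}
\end{array}
\]
\end{itemize}
Every entry of the table occurs.
\end{thm}

\begin{thm}\label{thmq}
Let $\cU$ be a quantum deformation of a simple Lie superalgebra $\g$. After
adjoining a root of $h$, which we rename $h$, it is a twist of:
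\begin{itemize}
\item[$a)$] the cocommutative Hopf superalgebra $U(\tg)$, if $\g$ is $psq(n)$,
$W(n)$ with $n\ge5$, $S(n)$, $\widetilde S(n)$ or $H(2k+1)$;
\item[$b)$] $A(\tg,t)$, if $\g$ is basic or $H(2k)$;
\item[$c)$] $Q(\g[[h]],a\delta_0)$, if $\g$ is $W(3)$, $W(4)$ or $spe(n)$ with
$n\ne4$;
\item[$d)$] $Q(\g[[h]],a\delta_0+b\delta_1)$, if $\g=spe(4)$.
\end{itemize}
Here $\tg$ is a formal deformation of the Lie superalgebra $\g$, the tensor
$t\in hS^2\tg$ is invariant, and $a,b\in h\CC[[h]]$. In cases $c)$ and $d)$ all
values of the parameters occur, and a universal $R$-matrix congruent to $1$
modulo $h$ exists only when the parameters vanish.
\end{thm}

The rest of this section finds the possible pairs $(\g,\fd)$.

\begin{lem}\label{lemns}
If $\fd$ is not simple, then $i)$ or $ii)$ holds.
\end{lem}
\prf
The $\g$-module $\fd/\g\cong\g^*$ is simple. Let $I$ be a nonzero proper ideal
of $\fd$. If $I\supset\g$, then $I=\g$. But a Lagrangian ideal is abelian, since
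$\langle[I,I],\fd\rangle=\langle I,[I,\fd]\rangle=0$. Hence $I\cap\g=0$ and
$\fd=\g\oplus I$. The same applies to $I^\perp$.

As $I$ is a simple $\g$-module, either $I=I^\perp$ or $I\cap I^\perp=0$. In the
first case $I$ is an abelian Lagrangian complement of $\g$, so $\delta$ is a
twist of $0$. In the second case $\fd=I\oplus I^\perp$, and both summands are
metric and isomorphic to $\g$. The projection $\fd\to\g$ along $I$ then maps the
canonical $r$-matrix of $\fd$ to a solution $r$ of (\ref{cybe}) with
$\delta=\partial r$.
\eop

\begin{lem}\label{lembasic}
If $\fd$ is basic, then $(\g,\fd)$ is $(spe(n),psl(n|n))$, $(W(3),sl(4|3))$ or
$(W(4),osp(8|8))$.
\end{lem}
\prf
Apply Theorem \ref{thmdel} to $\g_\ev\subset\fd_\ev$. The subalgebra $\fz'$ acts
semisimply on $\fd$ and $\fn$ acts nilpotently. Hence $\fn$ is the largest ideal
of $\g_\ev$ acting nilpotently on $\g$. The Levi factor of $\fp$ is the sum of
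two copies of $\g_\ev/\fn$.

Suppose that $\g$ is basic or strange. Then $\fn=0$, so
$\fd_\ev\cong\g_\ev\oplus\g_\ev$. The basic superalgebras whose even part is a
sum of two isomorphic ideals are $osp(3|2)$, $osp(5|4)$ and $psl(n|n)$. For
these, $(\g_\ev,\dim\g_\od)$ would be $(sl(2),3)$, $(sp(4),10)$ and
$(sl(n),n^2)$. On the other hand, the simple superalgebras with simple even part
and nonzero odd part are $osp(1|2p)$, $psq(n)$ and $spe(n)$. They give
$(sp(2p),2p)$, $(sl(n),n^2-1)$ and $(sl(n),n^2)$. Only $spe(n)\subset psl(n|n)$
remains.

Suppose that $\g$ is $S(n)$, $\widetilde S(n)$ or $H(n)$. Then $\fn\ne0$, while
$\g_\ev/\fn$ is semisimple, so $\fz=0$. This is impossible, because the Levi
factor of a proper parabolic subalgebra has a nonzero centre.

Suppose that $\g=W(n)$. Then $\g_\ev/\fn=gl(n)$. Thus $\fd$ has superdimension
$0$, and $\fd_\ev$ has rank $2n$ and dimension $n2^n$. The even parts of the
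three basic series in (\ref{sd0}) have rank $2p$. So $p=n$, and $2^n$ equals
$2n+2$, $4n$ or $4n+2$ respectively. For $n\ge3$, the first equation gives
$n=3$, the second gives $n=4$, and the third has no solution.
\eop

\begin{lem}\label{lemham}
If $\fd=H(2k)$ with $k\ge3$, then $k=3$ and $\g=spe(4)$.
\end{lem}
\prf
The superdimension of $\g$ is $-1$ and $\dim\g_\ev=4^{k-1}-1$ is odd. By
(\ref{sd1}), $\g=spe(2^{k-1})$. Its even part embeds in the Levi factor $so(2k)$
of $\fd_\ev$. Comparing ranks gives $2^{k-1}-1\le k$, so $k=3$.
\eop

The last column of the table will follow from a simple criterion.

\begin{lem}\label{lemcob}
If $\delta$ is coboundary, then $\g$ is the fixed subalgebra of an involutive
automorphism of $\fd$.
\end{lem}
\prf
Let $\fm$ be a $\g$-stable Lagrangian complement of $\g$. Then
$\langle[\fm,\fm],\g\rangle=\langle\fm,[\fm,\g]\rangle=0$, so
$[\fm,\fm]\subset\g$. The map equal to $1$ on $\g$ and to $-1$ on $\fm$ is
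therefore an automorphism.
\eop

\section{The case $spe(n)$}\label{secP}

Let $V=\CC^n$ and $M=V\otimes V$. Realizing $\fd=psl(n|n)$ on $V\oplus V^*$, with
$V^*$ odd, one has
\[
\fd_\ev=sl(V)\oplus sl(V)\,,\qquad \fd_\od=M\oplus M^*\,.
\]
Each copy of $sl(V)$ acts on its own factor of $M$. The subspaces $M$ and $M^*$
are abelian and isotropic, and the form pairs them. On $\fd_\ev$ the form is the
difference of the two trace forms. The subalgebra $\g=spe(n)$ is
\begin{equation}
\g=\Lambda^2V^*\oplus sl(V)\oplus S^2V\,, \label{spe}
\end{equation}
with $sl(V)$ embedded diagonally. We give these summands the degrees $-1,0,1$.
For $u\in\CC^*$, let $\gamma_u$ act by $u^{-1},1,u$ on $M^*,\fd_\ev,M$. It is an
isometric automorphism of $\fd$ preserving $\g$.

For $n=4$ there is an $sl(V)$-isomorphism $\varphi\mapsto\varphi^\sharp$ from
$\Lambda^2V^*$ to $\Lambda^2V\subset M$. Define $\iota_\lambda:\g\to\fd$ by
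\[
\iota_\lambda(\varphi)=\varphi+\lambda\varphi^\sharp\ \mbox{ on }\Lambda^2V^*\,,
\qquad \iota_\lambda={\rm id}\ \mbox{ on }sl(V)\oplus S^2V\,.
\]
This is a homomorphism. Indeed $M$ is abelian, and
$[\varphi,\psi^\sharp]+[\varphi^\sharp,\psi]=0$ because the symmetric square of
$\Lambda^2V^*$ does not contain the adjoint representation. The maps
$\iota_\lambda$ are Sergeev's spinor representations (see \cite{Sh}). For
$n\ne4$ we allow only $\lambda=0$. By Schur's lemma, and since $\Lambda^2V^*$
has no invariant skew form, $\iota_\lambda(\g)$ is isotropic. By dimension it is
Lagrangian.

We use the complement of \cite{LS}. Let $\fl_\ev$ consist of the pairs $(x,y)$
with $x$ upper triangular, $y$ lower triangular, and opposite diagonals. Let
\[
U={\rm span}\{e_i\otimes e_j: i<j\}\subset M\,,\qquad \fl_\od=U\oplus U^0\,,
\]
where $U^0\subset M^*$ is the annihilator. Then $\fl$ is Lagrangian and stable
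under $\fl_\ev$. It is a subalgebra, since
$\langle[\fl_\od,\fl_\od],\fl_\ev\rangle=0$. From $M=U\oplus S^2V$ we get
$M^*=U^0\oplus\Lambda^2V^*$. Looking first at components in $M^*$ and then in
$M$, we find $\fl\cap\iota_\lambda(\g)=0$ for every $\lambda$. Let
$\delta(\lambda)$ be the resulting cobracket, and put $\delta_0=\delta(0)$.

\begin{lem}\label{lemlin}
The cobracket $\delta_0$ is coboundary. For $n=4$ one has
$\delta(\lambda)=\delta_0+\lambda\delta_1$, where $\delta_1$ is a cobracket which
is not coboundary and whose double is $H(6)$.
\end{lem}
\prf
The subalgebra (\ref{spe}) is fixed by the involution attached to the odd form
on $V\oplus V^*$. This involution exchanges the two copies of $sl(V)$, so it
reverses the form of $\fd$. Its $(-1)$-eigenspace is thus a $\g$-stable
Lagrangian complement, and $\delta_0$ is coboundary.

Let $n=4$. The matrix of the pairing between $\iota_\lambda(\g)$ and $\fl$ is
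polynomial in $\lambda$ and always invertible. Hence $\delta(\lambda)$ is
polynomial in $\lambda$. Since $\gamma_u$ preserves $\fl$ and
$\gamma_u\iota_\lambda=\iota_{u^2\lambda}\gamma_u$, we have
\begin{equation}
\gamma_u\cdot\delta(\lambda)=\delta(u^2\lambda)\,. \label{scal}
\end{equation}
So the coefficient of $\lambda^k$ raises the degree by $2k$. A map
$\g\to\Lambda^2\g$ raises the degree by at most $3$, whence
$\delta(\lambda)=\delta_0+\lambda\delta_1$. The map $\delta_1$ is a cobracket,
being the limit of $\lambda^{-1}\delta(\lambda)$.

An involution of $\fd$ with fixed subalgebra $\iota_\lambda(\g)$ would act on
$\fd_\ev$ by $(x,y)\mapsto(y,x)$. It would then preserve the non-isomorphic
simple modules $M$ and $M^*$. Its odd fixed space would be the sum of its
intersections with $M$ and $M^*$, which forces $\lambda=0$. By Lemma
\ref{lemcob}, $\delta(1)$ is not coboundary, and hence neither is $\delta_1$.

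By Lemmas \ref{lemns}--\ref{lemham}, the double of $\delta_1$ is $psl(4|4)$ or
$H(6)$. By (\ref{scal}) it has automorphisms multiplying the form by an
arbitrary nonzero scalar. An automorphism of $psl(4|4)$ multiplies the form by
$\pm1$, as one sees on the even part. So the double is $H(6)$.
\eop

\begin{thm}\label{thmP}
A cobracket on $spe(n)$ with simple double is a twist of $a\delta_0$ if $n\ne4$,
and of $a\delta_0+b\delta_1$ if $n=4$, for some $a,b\in\CC$.
\end{thm}
\prf
We first determine the image of $\g$ in $\fd$, up to automorphisms of $\fd$.

Let $\fd=psl(n|n)$. By Theorem \ref{thmdel}, $\g_\ev$ is the graph of an
automorphism of $sl(V)$. If this automorphism were outer, $\fd_\od$ would contain
only adjoint and trivial $\g_\ev$-modules, contrary to (\ref{spe}). So we may
take $\g_\ev$ diagonal, and then
\[
\fd_\od=S^2V\oplus\Lambda^2V\oplus S^2V^*\oplus\Lambda^2V^*\,.
\]
The modules $S^2V$ and $S^2V^*$ occur once. Applying minus the supertranspose if
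necessary, we may assume $S^2V\subset\g_\od$. The other summand of $\g_\od$ is
isomorphic to $\Lambda^2V^*$. It does not lie in $M$, because
$[\g_\od,\g_\od]\ne0$. Since $\Lambda^2V\cong\Lambda^2V^*$ only for $n=4$, the
image of $\g$ is some $\iota_\lambda(\g)$.

Let $\fd=H(6)=\Lambda^1\oplus\dots\oplus\Lambda^5$, where
$\Lambda^j=\Lambda^j\CC^6$ and the bracket is the Poisson bracket modulo
constants. By the Levi--Malcev theorem we may take $\g_\ev=\Lambda^2=so(6)$. The
ten-dimensional summand of $\g_\od$ is one of the two halves of $\Lambda^3$, and
a reflection of $\CC^6$ exchanges these halves. The six-dimensional summand lies
in $\Lambda^1\oplus\Lambda^5$. It is not $\Lambda^5$, for then
$[\g_\od,\g_\od]\subset\Lambda^4\cap\g_\ev=0$. So it is the image of $\Lambda^1$
under $\exp(\ad\omega)$ for some $\omega\in\Lambda^6$. This is an automorphism of
$\fd$ which is the identity on $\Lambda^j$ for $j\ge2$. Thus the image of $\g$ is
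unique up to automorphisms, and it is the one given by $\delta_1$.

It follows that the cobracket is a twist of $\alpha\cdot a\delta(\lambda)$ or of
$\alpha\cdot b\delta_1$, for some automorphism $\alpha$ of $\g$. The restriction
of $\alpha$ to $sl(V)$ is inner, because $S^2V^*$ does not occur in $\g_\od$. By
Schur's lemma, $\alpha$ is the product of an element of $SL(V)$ and some
$\gamma_u$. An element of $SL(V)$ extends to an isometric automorphism of the
double, so it changes a cobracket by a twist. By (\ref{scal}), $\gamma_u$ fixes
$\delta_0$ and rescales $\delta_1$.
\eop

\section{The case $W(n)$}\label{secW}

The superalgebra $W(n)$ consists of the derivations $D=\sum f_i\partial_i$ of the
Grassmann algebra $\Lambda$ on $\xi_1,\dots,\xi_n$. It is graded by the Euler
field $E=\sum\xi_i\partial_i$. Put $\dv D=\sum(-1)^{|f_i|}\partial_if_i$. For $f$
homogeneous of degree $p$, one has
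\begin{equation}
\dv(fE)=(p-n)f\,. \label{div}
\end{equation}
The module $F_\mu$ of $\mu$-densities is $\Lambda$ with the action
\[
D\cdot v=D(v)+\mu\,(\dv D)\,v\,.
\]
The Berezin integral is an invariant functional on $F_1$.

From now on $n=3$ or $4$, $\g=W(n)$, and $\mu=1/(n-2)$.
\begin{itemize}
\item For $n=3$, let $V\subset F_1$ be the kernel of the integral. It has
dimension $(4|3)$, and $\g$ embeds in $\fd=sl(V)$. The dimensions of $\g$ and
$\fd$ are $(12|12)$ and $(24|24)$.
\item For $n=4$, let $V=F_{1/2}$. The form $\int vw$ is even, supersymmetric and
invariant, so $\g$ embeds in $\fd=osp(V)=osp(8|8)$. The dimensions are $(32|32)$
and $(64|64)$.
\end{itemize}
The form of $\fd$ vanishes on $\g$, because $\g$ has no nonzero invariant form.
So $\g$ is Lagrangian in both cases.

To construct a complement, write $\xi_{ij}=\xi_i\xi_j$ and so on, and order the
monomial basis of $V$ as follows:
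\begin{equation}
\begin{array}{ll}
n=3: & \xi_1,\ \xi_2,\ \xi_3,\ 1,\ \xi_{23},\ \xi_{13},\ \xi_{12}\,;\\[1mm]
n=4: & \xi_1,\ \xi_2,\ \xi_3,\ \xi_4,\ 1,\ \xi_{34},\ \xi_{24},\ \xi_{14},\\
& \xi_{23},\ \xi_{13},\ \xi_{12},\ \xi_{1234},\ \xi_{123},\ \xi_{124},\
\xi_{134},\ \xi_{234}\,.
\end{array} \label{order}
\end{equation}
Let $\fh\subset\fd$ be the diagonal subalgebra. Let $\fn_+\subset\fd$ consist of
the elements sending each monomial into the span of the preceding ones. For
$n=4$, taking complementary monomials reverses the order. So in both cases
$\fh\oplus\fn_+$ is a Borel subalgebra, with orthogonal $\fn_+$.

The span $\ft$ of the fields $\xi_i\partial_i$ is Lagrangian in $\fh$, since
$\dim\fh=2n$. Choose a Lagrangian complement $\ft'$ of $\ft$ in $\fh$, defined
over $\mathbb Q$. Then $\fl=\ft'\oplus\fn_+$ is a Lagrangian subalgebra of $\fd$.

\begin{lem}\label{lemtr}
One has $\g\cap\fl=0$.
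\end{lem}
\prf
Both subalgebras are stable under $\ft$. The monomials have distinct weights, so
the zero weight space of $\fd$ is $\fh$, where the intersection is
$\ft\cap\ft'=0$. It remains to show that a weight vector $D\in\g\cap\fn_+$
vanishes. Let $p$ be its degree.

If $p=-1$, then $D\cdot\xi_j$ is a constant. Since $1$ follows $\xi_j$ in
(\ref{order}), this constant is zero for all $j$, and $D=0$.

If $p=0$ and $D\ne0$, we may take $D=\xi_i\partial_j$ with $i\ne j$. It sends
$\xi_j$ to $\xi_i$, so $i<j$. For $k\ne i,j$ it sends $\xi_j\xi_k$ to
$\xi_i\xi_k$, which comes later in (\ref{order}). This is a contradiction.

If $p\ge1$, then $D\cdot\xi_j$ has degree at least $2$, so it vanishes. Hence
$D=fE$ with $f=-\mu\dv D$. By (\ref{div}), $(n-2)f=(n-p)f$, so either $f=0$ or
$p=2$. If $p=2$, then $D\cdot1=-f$ is a combination of monomials which follow
$1$. Again $f=0$.
\eop

Let $\delta_0$ be the cobracket of the Manin triple $(\fd,\g,\fl)$.

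\begin{thm}\label{thmW}
For $\g=W(3)$ or $W(4)$, the cobracket $\delta_0$ is not coboundary. Every
cobracket on $\g$ with simple double is a twist of $a\delta_0$ with $a\in\CC^*$.
\end{thm}
\prf
The fixed subalgebra of an involution of a reductive Lie algebra is reductive.
Since $\fd_\ev$ is reductive and $\g_\ev$ is not, Lemma \ref{lemcob} gives the
first assertion.

For the second, by Lemma \ref{lembasic} it suffices to show that any two
embeddings of $\g$ in $\fd$ differ by an automorphism of $\fd$. We use the
classification of the finite-dimensional simple $W(n)$-modules \cite{BL}. Up to
parity, such a module is trivial, or a full module $\Lambda\otimes L$ of tensor
fields with $L$ a simple $gl(n)$-module, or a module $d\Omega^k$ $(k\ge0)$ of
exact forms, or the dual of some $d\Omega^k$. For $k\ge1$, exactness of the de
Rham complex gives
\[
\dim d\Omega^k\ge\dim\Omega^k-\dim\Omega^{k-1}=2^n\binom{n+k-2}{k}>2^n\,.
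\]
So a nontrivial simple module of dimension at most $2^n$ is
$d\Omega^0=\Lambda/\CC$, or its dual, or some $F_\nu$.

For $n=3$, a faithful module of dimension $(4|3)$ is therefore $V$ or $V^*$.
These are exchanged by an automorphism of $sl(4|3)$.

For $n=4$, we need a faithful self-dual module of dimension $16$. The
eigenvalues of $E$ on $\Lambda/\CC$ are positive, so this $15$-dimensional module
is not self-dual. Hence neither it nor its dual is a composition factor, and the
module is some $F_\nu$ up to parity. The eigenvalues $k-4\nu$ $(0\le k\le4)$ of
$E$ must be symmetric about $0$, so $\nu=1/2$. The invariant form is unique up
to a scalar, and its supersymmetry fixes the parity. Thus the embedding is
unique up to conjugation.
\eop

Lemmas \ref{lemns}--\ref{lemham} and \ref{lemlin}, with Theorems \ref{thmP} and
\ref{thmW}, prove Theorem \ref{thmcl}.

\medskip

For $W(3)$ the quantum $R$-matrix can be written in closed form. Let $q\in\CC^*$
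and $z=q-q^{-1}$. Let $X$ be the vector representation of $U_q(gl(3))$, with
basis $x_1,x_2,x_3$ and braiding
\[
c(x_i\otimes x_i)=q\,x_i\otimes x_i\,,\quad
c(x_i\otimes x_j)=x_j\otimes x_i\,,\quad
c(x_j\otimes x_i)=x_i\otimes x_j+z\,x_j\otimes x_i\quad(i<j)\,.
\]
Let $Y$ be the span of the vectors $y_{ij}=q\,x_i\otimes x_j-x_j\otimes x_i$
$(i<j)$, and let $v:Y\to X\otimes X$ be the inclusion. We also write $c$ for the
induced braidings $X\otimes Y\to Y\otimes X$ and $Y\otimes Y\to Y\otimes Y$. On
the seven-dimensional space $N=X\oplus\CC e\oplus Y$, define an operator $B$ on
$N\otimes N$ by
\begin{equation}
\begin{array}{l}
B|_{X\otimes X}=c\,,\qquad B(e\otimes e)=-q^{-1}e\otimes e\,,\qquad
B|_{Y\otimes Y}=-q\,c^{-1}\,,\\[2mm]
B(x\otimes e)=q\,e\otimes x\,,\\[1mm]
B(e\otimes x)=q^{-1}x\otimes e+z\,e\otimes x\,,\\[2mm]
B(x\otimes y)=q^{-1}c(x\otimes y)\,,\\[1mm]
B(y\otimes x)=q\,c^{-1}(y\otimes x)+z\,y\otimes x\,,\\[2mm]
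B(e\otimes y)=-q^{-1}y\otimes e+z\,v(y)\,,\\[1mm]
B(y\otimes e)=-q\,e\otimes y+z\,y\otimes e-q^2z\,v(y)\,,
\end{array} \label{defB}
\end{equation}
where $x\in X$ and $y\in Y$. Let $P$ be the ordinary flip of $N\otimes N$. Let
$P_s$ be the graded flip for which $X$ is even and $e$, $Y$ are odd.

\begin{thm}\label{thmR}
One has $(B-q)(B+q^{-1})=0$, and the $49\times49$ matrix $R=PB$ satisfies
\[
R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}\,.
\]
At $q=1$, $R$ is the superidentity matrix $PP_s$. For $q=e^h$ one has
$qP_sB=1+hr+O(h^2)$, where $r/2$ is the canonical element of a Manin triple in
$sl(N)\cong sl(4|3)$, and the second tensor factors of $r$ span $W(3)$.
\end{thm}
\prf See the Appendix. \eop

\section{Hopf and braided structures}

We now prove Theorem \ref{thmq}. By (Q1), $\cU=Q(\tg,\delta)$. Let
$K=\bigcup_m\CC((h^{1/m}))$ and $\g_K=\tg\otimes K$. The field $K$ is abstractly
isomorphic to $\CC$, and $\delta_0,\delta_1$ are defined over $\mathbb Q$. So
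Theorem \ref{thmcl} holds over $K$. We have to compare $\g_K$ with $\g$, and to
show that the twists found over $K$ have no poles.

\begin{lem}\label{lemgen}
The superalgebra $\g_K$ is simple, and if it is metric then so is $\g$. If one of
$\g$, $\g_K$ is of type $spe(n)$, $W(3)$ or $W(4)$, then $\tg\cong\g[[h]]$.
\end{lem}
\prf
An ideal of $\g_K$ specializes at $h=0$ to an ideal of $\g$ of the same
dimension. A nonzero invariant form, suitably rescaled, specializes to a nonzero
invariant form. This proves the first assertion.

The superalgebras $\g$ and $\g_K$ have the same graded dimension. The two series
in (\ref{sd1}) have no dimension in common. Indeed, $n^2-1=(m-1)2^{m-1}$ is
impossible for $m=5$. For $m\ge7$ it forces $2^{m-2}$ to divide $n+1$ or $n-1$,
and then $n^2-1\ge2^{m-2}(2^{m-2}-2)>(m-1)2^{m-1}$. So $spe(n)$ is determined by
its graded dimension.

By (\ref{sd0}) the same is true of $W(4)$, while $W(3)$ shares its graded
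dimension only with $sl(3|2)$. The metric superalgebra $sl(3|2)$ cannot
specialize to $W(3)$. Nor can $W(3)$ specialize to $sl(3|2)$, because the Killing
forms of their even parts have ranks $9$ and $11$.

Hence $\g_K\cong\g\otimes K$. Both the generic and the special value of the
bracket of $\tg$ thus lie in the orbit of $\g$ under
$GL(\g_\ev)\times GL(\g_\od)$. This orbit is locally closed and the orbit map is
smooth. So the bracket lifts to a $\CC[[h]]$-point of the group, which gives
$\tg\cong\g[[h]]$.
\eop

\noindent{\bf Proof of Theorem \ref{thmq}:}
In cases $a)$ and $b)$, Lemma \ref{lemgen} and Theorem \ref{thmcl} give
$\delta=\partial r$, where $r\in\g_K\otimes\g_K$ solves (\ref{cybe}). In case
$a)$, moreover, $r+r_{21}=0$. Suppose that $r$ has valuation at most $0$. Since
$\delta\equiv0$ modulo $h$, the leading coefficient $\bar r\ne0$ of $r$ is a
$\g$-invariant solution of (\ref{cybe}). But a nonzero invariant tensor is a
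Casimir element, for which the left side of (\ref{cybe}) is
$\pm[\bar r_{12},\bar r_{23}]\ne0$. So $r$ has positive valuation, and (Q3)
applies after adjoining a root of $h$.

In cases $c)$ and $d)$ we may take $\tg=\g[[h]]$. Over $K$ we have
\[
\delta=a\delta_0+b\delta_1+\partial f\,,
\]
where $f$ solves the twist equation for $a\delta_0+b\delta_1$, and $b=0$ in case
$c)$. Suppose that the least valuation $m$ of $a,b,f$ is at most $0$. Let
$\bar a,\bar b,\bar f$ be their coefficients of $h^m$. Then
$\bar a\delta_0+\bar b\delta_1+\partial\bar f=0$. By homogeneity, $\bar f$ solves
the twist equation for $\bar a\delta_0+\bar b\delta_1$. This cobracket is
therefore triangular, so $\bar a=\bar b=0$ by Theorem \ref{thmcl}. Then $\bar f$
is invariant, hence zero because $\g$ is not metric. This contradiction shows
that $a,b,f$ have positive valuation, and (Q2) applies. All values of $a,b$
occur by (Q1).

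Finally let $(a,b)\ne(0,0)$. The leading term of $\Delta-\Delta^{op}$ in
$Q(\g[[h]],a\delta_0+b\delta_1)$ is a cobracket $\delta'$ from the table of
Theorem \ref{thmcl}. Suppose that there is a universal $R$-matrix congruent to
$1$. It is not equal to $1$, so it has the form $1+h^m\rho+\dots$ with
$\rho\ne0$. The coproduct identities for $R$ give $\rho\in\g\otimes\g$, and the
Yang--Baxter equation gives (\ref{cybe}) for $\rho$. Since $R_{21}R$ commutes
with the coproduct, $\rho+\rho_{21}$ is invariant, hence zero. Also
$\partial\rho\ne0$, since $\g$ has no invariant two-tensor. The relation
$\Delta^{op}=R\Delta R^{-1}$ now gives $\delta'=\partial\rho$. So $\delta'$ is
triangular, contrary to Theorem \ref{thmcl}. The existence of such an $R$-matrix
is preserved by twists, so the proof is complete.
\eop

\section{Conclusion}

Theorem \ref{thmq} extends Drinfeld's uniqueness theorem to the whole of Kac's
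list. A simple Lie superalgebra without an even invariant form has a
non-triangular quantum deformation exactly when it is $spe(n)$, $W(3)$ or
$W(4)$. The only simple superalgebras with a cobracket that is not coboundary
are $spe(4)$, $W(3)$ and $W(4)$.

Simplicity is essential. Olshanski's deformation of $q(n)$ has no analogue for
the simple subquotient $psq(n)$. The pairs $psq(n)\subset psl(n|n)$ and
$H(2k-1)\subset H(2k)$, which are listed in \cite{LS} as Examples $2.1'$ and
$2.3'$, fall one odd dimension short of being Lagrangian. This is why they are
absent from Theorem \ref{thmcl}. Non-simple superalgebras, such as $q(n)$ or the
superalgebra $gl(1|1)$ of \cite{FHR}, are not covered by our results.

The classification is up to twist, and we have not enumerated the twists
themselves. Already for Lie algebras, that problem contains the classification
of quasi-Frobenius subalgebras. For $W(4)$, applying (Q3) to the double gives a
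formal $256\times256$ $R$-matrix on the half-densities. We have not computed a
closed formula for it analogous to (\ref{defB}).

\section*{Appendix: Proof of Theorem \ref{thmR}}

The entries of $B$ are Laurent polynomials in $q$, so we may assume that $q$ is
generic. We regard $\CC e$ as the trivial $U_q(gl(3))$-module. Then every term
of (\ref{defB}) is a module map. Without the terms containing $v$, the operator
$B$ is a gluing of three Hecke operators in the manner of Majid and Markl
\cite{MM}. We order the summands of $N$ by $X<\CC e<Y$, and call a tensor
product of summands {\em ordered} if its factors are non-decreasing.

\medskip

$\clubsuit$
We first prove $B^2=zB+1$. This is clear on $X\otimes X$ and on $e\otimes e$. The
module $Y\otimes Y$ has two simple summands, of highest weights $(2,2,0)$ and
$(2,1,1)$. The braiding acts on them by $q^2$ and $-1$, so $B$ acts by $-q^{-1}$
and $q$. On $x\otimes e$, $x\otimes y$ and $e\otimes y$, the relation follows
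directly from (\ref{defB}) and $cv=-q^{-1}v$. It then holds on the images of
these vectors under $B$, hence on all of $N\otimes N$.

\medskip

$\clubsuit$
The Yang--Baxter equation is equivalent to the vanishing of
\[
\Omega=B_1B_2B_1-B_2B_1B_2\,,\qquad B_1=B\otimes1\,,\quad B_2=1\otimes B\,.
\]
The quadratic relation gives $\Omega B_1=(z-B_2)\Omega$ and
$\Omega B_2=(z-B_1)\Omega$. So $\ker\Omega$ is stable under $B_1$ and $B_2$. The
ordered products generate $N^{\otimes3}$ under these operators, by induction on
the number of factors $e$ and then on the number of inversions. It is therefore
enough to prove $\Omega=0$ on ordered products.

On an ordered product, the terms without $v$ cancel. For three equal or three
distinct summands, this is the braid relation for $c$. For exactly two equal
summands, it is the naturality of $c$. Terms containing $v$ arise only when both
$e$ and $Y$ are present, and $v$ then occurs once. This leaves three cases.

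\medskip

$\clubsuit$
On $X\otimes e\otimes Y$, the terms containing $v$ in $B_1B_2B_1$ and in
$B_2B_1B_2$ are $z(v\otimes1)c$ and $z\,c_2c_1(1\otimes v)$. They are equal by
naturality.

On $e\otimes e\otimes y$, let $w_i$ be the tensor $z\,v(y)$ with $e$ inserted in
position $i$. The part of $B_1B_2(e\otimes e\otimes y)$ containing $v$ is
\[
w=z\,w_1+q^{-1}(w_2-w_3)\,.
\]
Since $B_1$ acts on $e\otimes e\otimes y$ by $-q^{-1}$, we need $B_2w=-q^{-1}w$.
This follows from
\[
B_2w_1=-q^{-1}w_1\,,\qquad B_2w_2=q^{-1}w_3+z\,w_2\,,\qquad B_2w_3=q\,w_2\,.
\]

On $e\otimes Y\otimes Y$, write $B_Y=-q\,c^{-1}$, $u_1=z\,v\otimes1$ and
$u_2=1\otimes z\,v$. The part of $B_2B_1$ containing $v$ is the map
$w=B_2u_1-q^{-1}u_2$ on $Y\otimes Y$. We need $B_1w=wB_Y$. Naturality gives
$B_1B_2u_1=q^{-2}u_2\,c$. Hence $w=w'+B_1w'B_Y$ with $w'=B_2u_1$. The quadratic
relations for $B_1$ and $B_Y$ then give
\[
B_1w=B_1w'+w'B_Y+z\,B_1w'B_Y=wB_Y\,.
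\]
This proves the Yang--Baxter equation.

\medskip

$\clubsuit$
At $q=1$, formulae (\ref{defB}) give $B=P_s$. So $qP_sB=1+hr+O(h^2)$, and $r$
solves (\ref{cybe}). The quadratic relation gives
\begin{equation}
r+r_{21}=2(P_s+1\otimes1)\,. \label{cas}
\end{equation}
Since $N$ has superdimension $-1$, the right side is twice the Casimir element
of $sl(N)$. Identify $N$, with its parity reversed, with the module $V$ of
Section \ref{secW} by
\[
x_i=\xi_i\,,\qquad e=1\,,\qquad y_{ij}=-\xi_i\xi_j\,.
\]
Then $r$ has total degree zero. Let $\g'=\bigoplus\g'_k$ be the span of its
second tensor factors.

The classical limit of $Pc$ is
$r_c=\sum_i E_{ii}\otimes E_{ii}+2\sum_{i<j}E_{ij}\otimes E_{ji}$. Together with
(\ref{defB}), this shows that the first tensor factors of $r$ are triangular for
the order (\ref{order}). In particular none has degree $2$, so $\g'_{-2}=0$. Those
of degree $1$ are the maps $e\mapsto x_i$. By the formulae for $B(e\otimes x)$
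and $B(e\otimes y)$, the corresponding second factors are $\pm2\partial_i$. So
$\g'_{-1}=W(3)_{-1}$.

The off-diagonal first factors of degree $0$ come from $r_c$ and $-(r_c)_{21}$.
Their second factors are the multiples of $\xi_i\partial_j$ with $i\ne j$. For
the diagonal part, let $T_i$ be the action of $\xi_i\partial_i$ on $V$. It is $0$
on the monomials containing $\xi_i$ and $-1$ on the others. Reading off the
powers of $q$ in (\ref{defB}), one finds that the projectors on $x_i$, $e$ and
$y_{ij}$ have the second factors
\[
T_i-(T_1+T_2+T_3)\,,\qquad 0\,,\qquad -T_i-T_j\,.
\]
So $\g'_0=W(3)_0$.

Thus $\g'\subset sl(N)$, and (\ref{cas}) gives $r\in sl(N)\otimes sl(N)$.
Contracting (\ref{cas}) with an element of $\g'^\perp$ shows that
$\g'^\perp\subset\g'$. Since $W(3)$ is Lagrangian, it follows that
$W(3)_k\subset\g'_k$ for $k=1,2$. The triangular operators of degrees $-1$ and
$-2$ are the maps $Y\to X$ and $Y\to\CC e$. So $\dim\g'_1\le9$ and
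$\dim\g'_2\le3$, which are the dimensions of $W(3)_1$ and $W(3)_2$. Hence
$\g'=W(3)$.

By (\ref{cybe}), the first tensor factors of $r$ span a subalgebra. It has the
same dimension $24$ as $\g'$. By (\ref{cas}) it contains its orthogonal and,
together with $W(3)$, spans $sl(N)$. It is therefore a Lagrangian complement of
$W(3)$, and $r/2$ is the canonical element of this Manin triple.
\eop

\end{document}
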